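\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rq}[Th]{Remark}
\newtheorem*{Conj}{Conjecture}
\newtheorem*{LemA}{Lemma A}
\numberwithin{equation}{section}

\begin{document}

\title[Multi-bubble structure for the mass-critical NLS]{On the multi-bubble structure of general solutions of the mass-critical non-linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing $L^2$-critical non-linear Schr\"odinger equation in $\RR^d$, $d\ge1$. We prove that every $H^1$ solution which blows up in finite time concentrates at finitely many points and converges strongly in $L^2$ elsewhere, as conjectured by Merle and Rapha\"el. Nothing is assumed on the size, the symmetry or the blow-up rate. It follows that every global solution with finite variance splits into a free wave and finitely many packets with distinct velocities. For $d\le15$, the solution is a modulated multi-soliton plus radiation when these packets have minimal mass.
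\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalities on the mass-critical equation}

We consider, in any dimension $d\ge1$, the equation
\begin{equation}\label{NLS}\tag{NLS}
\partial_tu=i\big(\Delta u+|u|^{\frac4d}u\big),\qquad u:I\times\RR^d\to\CC .
\end{equation}
For $d=2$, this is the cubic equation which describes the self-focusing of laser beams. Throughout, $q:=2+\frac4d$.

The Cauchy problem is locally well-posed in $H^1(\RR^d)$ and in $L^2(\RR^d)$; see \cite{caz}. An $H^1$ solution conserves its mass $\|u(t)\|_{L^2}^2$ and its energy
\[E(u)=\frac12\int_{\RR^d}|\nabla u|^2\,dx-\frac1q\int_{\RR^d}|u|^q\,dx .\]
If its forward lifespan $T$ is finite, then $\|\nabla u(t)\|_{L^2}\to+\infty$ as $t\to T$, and $u$ is said to blow up at $T$. The equation is invariant under translations, phase rotations, Galilean boosts and the scaling $u\mapsto r^{d/2}u(r^2t,rx)$. It also has the pseudo-conformal symmetry: if
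\begin{equation}\label{pc}
u(t,x)=t^{-\frac d2}e^{i\frac{|x|^2}{4t}}\,v\Big(-\frac1t,\frac xt\Big),\qquad t>0,
\end{equation}
then $u$ is a solution if and only if $v$ is.

\medskip

Let $Q$ be the ground state, that is the positive radial $H^1$ solution of $\Delta Q+Q^{1+4/d}=Q$. The images of $e^{it}Q$ under translations, phase rotations, boosts and scaling are the \emph{solitons}. A \emph{multi-soliton} is a solution which approaches, as $t\to+\infty$, a sum of $K$ solitons with distinct velocities. Multi-solitons of \eqref{NLS} were constructed by Merle \cite{merle}; see \cite{MM,CMM} for other powers. C\^ote and Friederich \cite{CF} studied their smoothness and proved, for $d\le2$, that they are unique among the solutions converging at a rate $t^{-N}$, with $N$ large. Cao, Su and Zhang \cite{CSZ} lowered this rate under conditions on the parameters.

In all these works the asymptotic form of the solution is prescribed. Multi-solitons matter because this form is expected to be the general one, up to radiation. By \eqref{pc}, a $K$-soliton corresponds to a solution which blows up at $K$ points, and it is in these terms that the expectation has been made precise.

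\begin{Conj}[Merle and Rapha\"el \cite{MR}]
Let $u$ be an $H^1$ solution of \eqref{NLS} which blows up at $T<+\infty$. There exist finitely many points $x_k$, masses $m_k\ge\|Q\|_{L^2}^2$ and $u^*\in L^2(\RR^d)$ such that, as $t\to T$, $u(t)\to u^*$ in $L^2$ outside any neighborhood of the $x_k$, and
\[|u(t)|^2\rightharpoonup\sum_km_k\delta_{x_k}+|u^*|^2 .\]
\end{Conj}

For $\|u\|_{L^2}=\|Q\|_{L^2}$, this follows from Merle's classification \cite{merle93}. Merle and Rapha\"el \cite{MR} proved it for masses slightly above $\|Q\|_{L^2}^2$, relying on a spectral property of $Q$. For large masses, concentration results go back to Merle and Tsutsumi \cite{MT}, and Nawa \cite{nawa} described limits of $|u(t_n)|^2$ along sequences of times. For radial solutions, Kwak and Kwon \cite{KK} recently obtained an asymptotic profile in their work on the blow-up rate.

To our knowledge, the conjecture has remained open for large solutions without symmetry. One has to rule out concentration points which wander without converging, escape to infinity, or leave a singular measure behind them.

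\subsection{Main results}

Our first result proves the conjecture. It also locates the concentrated mass at the parabolic scale and gives some regularity of $u^*$.

\begin{Th}[Resolution at the blow-up time]\label{th:blow}
Let $d\ge1$ and let $u\in\mathscr C([0,T),H^1(\RR^d))$ be a solution of \eqref{NLS} which blows up at $T<+\infty$. There exist $K\ge1$ distinct points $x_1,\dots,x_K$, masses $m_k\ge\|Q\|_{L^2}^2$ and $u^*\in L^2(\RR^d)$, with
$\|u(0)\|_{L^2}^2=\sum_km_k+\|u^*\|_{L^2}^2$, such that the following holds.
\begin{enumerate}
\item[(i)] As $t\to T$, we have $u(t)\to u^*$ in $L^2\big(\RR^d\setminus\bigcup_kB(x_k,R)\big)$ for all $R>0$, and
\[|u(t)|^2\rightharpoonup\sum_{k=1}^Km_k\delta_{x_k}+|u^*|^2\]
against bounded continuous functions.
\item[(ii)] Let $A\ge2$ and $B_k(t):=B(x_k,A\sqrt{T-t})$. Then
\begin{equation}\label{parab}
\limsup_{t\to T}\Big(\|u(t)-u^*\|^2_{L^2(\RR^d\setminus\bigcup_kB_k(t))}+\sum_{k=1}^K\Big|\int_{B_k(t)}|u(t)|^2dx-m_k\Big|\Big)\le C\,\frac{\log A}{A^2},
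\end{equation}
where $C$ depends only on $d$ and on the mass of $u$.
\item[(iii)] For all $s<\frac12$, $u^*$ is of class $H^s$ outside any neighborhood of the $x_k$.
\end{enumerate}
\end{Th}

\begin{Rq}
Known examples show that little more can hold in general. Every $K$ occurs \cite{merle}, and $u^*$ may be non-zero \cite{BW}. For $d=2$, $m_k$ may be any multiple of $\|Q\|_{L^2}^2$ \cite{MaR}. In the log-log regime, $u^*$ is singular at the blow-up point, and $\sqrt{T-t}$ cannot be replaced by a higher power of $T-t$ \cite{MR}.
\end{Rq}

The counterpart for large times says that every global solution with finite variance is organized like a multi-soliton with radiation.

\begin{Th}[Resolution for large times]\label{th:glob}
Let $d\ge1$ and let $u\in\mathscr C([0,+\infty),H^1(\RR^d))$ be a solution of \eqref{NLS} with $xu(0)\in L^2$. There exist $K\ge0$ distinct velocities $v_k\in\RR^d$, masses $m_k\ge\|Q\|_{L^2}^2$ and $u_+\in L^2(\RR^d)$, with $\|u(0)\|_{L^2}^2=\sum_km_k+\|u_+\|_{L^2}^2$, such that \eqref{parab} holds as $t\to+\infty$, with $B_k(t):=B(v_kt,A\sqrt t)$ and with $e^{it\Delta}u_+$ in place of $u^*$.
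\end{Th}

\begin{Rq}
Statements of this type are called weak soliton resolution by Hassell, Jia and Wu \cite{HJW}. Earlier results, such as those of Tao \cite{tao} and Jia \cite{jia} for mass-supercritical equations with $d\ge5$, concern solutions which are bounded in $H^1$. No such bound is assumed here, and it may indeed fail \cite{MaR}.
\end{Rq}

When the masses are minimal, Dodson's classification \cite{dod1,dod2} allows us to identify the concentrated parts.

\begin{Th}[Minimal concentration]\label{th:min}
Let $d\le15$. Assume in Theorem \ref{th:blow} that $m_k=\|Q\|_{L^2}^2$ for all $k$, which is the case if $\|u(0)\|_{L^2}^2=K\|Q\|_{L^2}^2$. Then there exist parameters $\lambda_k(t)=\mathrm o(\sqrt{T-t})$, $y_k(t)=x_k+\mathrm O(\sqrt{T-t})$, $\xi_k(t)$ and $\gamma_k(t)$ such that
\[\Big\|u(t)-u^*-\sum_{k=1}^K\lambda_k^{-\frac d2}Q\Big(\frac{x-y_k}{\lambda_k}\Big)e^{i(\xi_k\cdot x+\gamma_k)}\Big\|_{L^2}\to0\qquad\text{as }t\to T.\]
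The same holds in Theorem \ref{th:glob} as $t\to+\infty$, with $e^{it\Delta}u_+$ in place of $u^*$, $\lambda_k(t)=\mathrm o(\sqrt t)$ and $y_k(t)=v_kt+\mathrm O(\sqrt t)$.
\end{Th}

\begin{Rq}
We do not determine the possible values of $m_k$, nor the shape of a concentrated part with $m_k>\|Q\|_{L^2}^2$. We do not prove either that the parameters in Theorem \ref{th:min} converge, which would be needed to apply \cite{CF}.
\end{Rq}

\subsection{A priori estimates for general solutions}

These results rest on two estimates whose constants do not involve the $H^1$ norm of the solution. The first one controls the kinetic energy wherever the mass is not concentrated. The second one controls the motion of the whole mass, concentrated or not.

\begin{Th}\label{th:apriori}
There exists $\eta_0=\eta_0(d)>0$ and, for all $M\ge1$, there exists $C=C(d,M)$ with the following property. Let $u\in\mathscr C([t_0-\tau,t_0+\tau],H^1(\RR^d))$ be a solution of \eqref{NLS} with mass at most $M$ and energy $E$. Set
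\[\mathcal N(t):=\Big\{x\in\RR^d\ \Big|\ \int_{B(x,\sqrt\tau)}|u(t,y)|^2dy\le\eta_0\Big\}.\]
Then
\begin{equation}\label{kin}
\int_{t_0-\tau}^{t_0+\tau}(\tau-|t-t_0|)\int_{\mathcal N(t)}|\nabla u|^2\,dx\,dt\le C(\tau+|E|\tau^2).
\end{equation}
Moreover, for all bounded $\phi\in\mathscr C^2(\RR^d,\RR)$,
\begin{equation}\label{zyg}
\Big|\int_{\RR^d}\phi\,\big(|u(t_0+\tau)|^2-2|u(t_0)|^2+|u(t_0-\tau)|^2\big)dx\Big|\le C\|\nabla^2\phi\|_{L^\infty}(\tau+|E|\tau^2).
\end{equation}
\end{Th}

\subsection{Outline of the paper and the proofs}

\subsubsection{The main content}

Section \ref{sec:apriori} proves Theorem \ref{th:apriori} by a localized virial argument, in the line of Ogawa and Tsutsumi \cite{OT}. Since $\|\nabla u\|_{L^2}$ may be arbitrarily large, the weight must be exactly quadratic near each concentration point. We know neither the number nor the positions of these points. We therefore let the weight be selected, at each time, by a maximization problem. The second derivative in time of a maximum is bounded below by that of the function which attains it, so the selected weight is never differentiated in time.

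The idea of taking a maximum over cluster decompositions comes from Graf's construction in $N$-body scattering \cite{graf}. Here the clusters are not given in advance, and a logarithmic penalty forces the transition zones to carry little mass. Virial multipliers adapted to the mass density are also used by Liu and Yang \cite{LY}, following Yang, to prove blow-up for mass-supercritical equations. Theirs are one-dimensional and are defined by a projection.

For $d\ge2$ there is a second difficulty. A convex function which is constant on a ball has a very anisotropic Hessian near the boundary of that ball, and this Hessian does not control the non-linear term. We keep the resulting error and show that it is controlled by the same estimate at a smaller scale. Its coefficient is small enough for an iteration over all scales to converge.

In Section \ref{sec:blow}, we deduce from \eqref{zyg} that $|u(t)|^2$ has a limit. Estimate \eqref{kin} then yields a local Strichartz bound away from the large atoms of this limit, from which the theorems follow.

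\subsubsection{Notation and quoted results}

We write $N(z):=|z|^{4/d}z$ and $q':=\frac q{q-1}$. For a non-negative integrable function $\rho$, we write $\rho(U):=\int_U\rho$. The norm of a matrix is its operator norm. The \emph{size} of a function on a time interval $I$ is its norm in $L^q(I\times\RR^d)$.

We use the Strichartz estimates, and the following virial identity (see \cite{OT} and \cite[Section 6.5]{caz}). If $u$ is an $H^1$ solution and $a$ is smooth and bounded together with its first four derivatives, then $t\mapsto\int a|u(t)|^2$ is $\mathscr C^2$ and its second derivative is $\mathcal V(a,u(t))$, where
\begin{equation}\label{virial}
\mathcal V(a,v):=4\,\mathrm{Re}\int\nabla^2a(\nabla v,\nabla\overline v)-\frac4{d+2}\int\Delta a\,|v|^q-\int\Delta^2a\,|v|^2 .
\end{equation}

The next three results are needed only for the lower bound $m_k\ge\|Q\|_{L^2}^2$ and for Theorem \ref{th:min}.

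\smallskip\noindent\textbf{(Q1)} \emph{Stability} \cite[Theorem 3.7]{KV}. Given $M,L,\epsilon>0$, there exists $\delta>0$ with the following property. Let $\partial_tw=i(\Delta w+N(w))+e$ on an interval $I\ni t_0$, where $w$ has mass at most $M$ and size at most $L$. Assume $\|e\|_{L^1_tL^2_x+L^{q'}_{t,x}}\le\delta$ and $\|v_0-w(t_0)\|_{L^2}\le\delta$. Then the solution $v$ of \eqref{NLS} with $v(t_0)=v_0$ exists on $I$, and $v-w$ has size at most $\epsilon$.

\smallskip\noindent\textbf{(Q2)} \emph{Critical mass} (\cite{dod0} and \cite[Proposition 2.1]{TVZ}). For each $m<\|Q\|_{L^2}^2$, the $L^2$ solutions with mass at most $m$ are global and have uniformly bounded size on $\RR$. Moreover, let $v_n$ be solutions whose masses tend to $\|Q\|_{L^2}^2$ and whose sizes before and after $t_n$ both tend to $+\infty$. Then a subsequence of $v_n(t_n)$ converges in $L^2$ modulo translations, phase rotations, boosts and scaling.

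\smallskip\noindent\textbf{(Q3)} \emph{Rigidity} \cite{dod1,dod2}. If $d\le15$, a maximal $L^2$ solution with mass $\|Q\|_{L^2}^2$ and infinite size is a soliton or a pseudo-conformal image of a soliton. In the second case, its size is finite in one of the two time directions.

\section{Proof of the a priori estimates}\label{sec:apriori}

Fix $M\ge1$. The constant $\eta_0\in(0,1)$ is chosen in Step 2 and depends only on $d$. The parameter $\eta\in(0,\frac1{12})$ is then taken small in terms of $d$ and $M$. Set
\[h(s):=\eta_0+\eta\log s,\qquad\overline R:=e^{M/\eta},\qquad\varepsilon:=\eta\Big(\log\frac1\eta+2M+3\Big),\qquad\theta:=\frac14e^{-\varepsilon/\eta}.\]
Note that $\theta=\frac14e^{-2M-3}\eta$. We require $32\varepsilon\le\eta_0$. In this section, $C_d$ denotes constants depending only on $d$, and $C$ denotes constants depending only on $d$ and $M$.

\subsection{\underline{Step 1}: A variational choice of the weight}

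Let $n:=2d+1$. Choose a smooth non-decreasing function $\sigma$ on $[0,+\infty)$, with $\sigma=0$ on $[0,\frac12]$ and $\sigma=1$ on $[2,+\infty)$, such that $\int_0^\infty2s(1-\sigma^n)\,ds=1$. This is possible because the integral can take any value in $(\frac14,4)$. Define
\[\beta(x):=\int_{|x|}^{+\infty}2s\big(1-\sigma(s)^n\big)\,ds .\]
The function $\beta$ is smooth and radially non-increasing. It equals $1-|x|^2$ for $|x|\le\frac12$ and vanishes for $|x|\ge2$. With $\sigma$ evaluated at $|x|$, we compute
\[2I+\nabla^2\beta=2\sigma^nI+2n\sigma^{n-1}\sigma'\,\frac{x\otimes x}{|x|},\]
so that
\begin{equation}\label{hess}
2I+\nabla^2\beta\ge2\sigma^nI,\qquad\tr(2I+\nabla^2\beta)\le C_d\,\sigma^{n-1}.
\end{equation}

A \emph{configuration} is a finite, possibly empty, family $\cB=(c_j,R_j)_j$ with $c_j\in\RR^d$ and $R_j\ge1$. We associate with it the functions
\[\beta_j(x):=R_j^2\,\beta\Big(\frac{x-c_j}{R_j}\Big),\qquad W_\cB:=\max_j\beta_j\qquad(W_\emptyset:=0).\]
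Let $\rho\ge0$ be such that $\rho(\RR^d)\le M$. We set
\[J(\cB,\rho):=\int W_\cB\,\rho-\sum_jR_j^2\big(h(R_j)+2\eta\big),\qquad J^*(\rho):=\sup_\cB J(\cB,\rho).\]
Removing an element with $R_j>\overline R$ increases $J$, because $h(R_j)>M$. Hence
\begin{equation}\label{Jbound}
0\le J^*(\rho)\le M\overline R^2 .
\end{equation}
We call $\cB$ \emph{almost optimal} for $\rho$ if $J(\cB,\rho)\ge J^*(\rho)-\eta$. Finally, the points at which $\rho$ is not concentrated at scale $r>0$ form the set
\[\Omega_r(\rho):=\big\{x\in\RR^d\ \big|\ \forall\,s\ge r,\ \ \rho(B(x,s))\le h(s/r)\big\}.\]

\begin{Lem}\label{lem:config}
Let $\cB$ be almost optimal for $\rho$, and let $W=W_\cB$.
\begin{enumerate}
\item[(a)] $\cB$ has at most $M/\eta_0$ elements, $R_j\le\overline R$, and $|c_i-c_j|\ge10\max\{R_i,R_j\}$ for $i\ne j$. In particular, $W=\sum_j\beta_j$ is smooth.
\item[(b)] Each annulus $\mathcal C_j:=\{\frac14R_j\le|x-c_j|\le3R_j\}$ satisfies $\rho(\mathcal C_j)\le32\varepsilon$.
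\item[(c)] For all $x\in\RR^d$, $\rho(B(x,1)\cap\{W=0\})\le2\eta_0$.
\item[(d)] If $|x-c_j|\le2R_j$, then $x\notin\Omega_4(\rho)$. If $\frac12R_j\le|x-c_j|\le2R_j$, then $x\in\Omega_\theta(\rho)$.
\end{enumerate}
\end{Lem}

\begin{proof}
We compare $\cB$ with the configurations obtained by removing or adding one element.

Split $\{W>0\}$ into disjoint Borel sets $Z_j\subset B(c_j,2R_j)$ on which $W=\beta_j$. Removing the element $j$ lowers $\int W\rho$ by at most $\int_{Z_j}\beta_j\rho$, and it cannot raise $J$ by more than $\eta\le\eta R_j^2$. Thus
\begin{equation}\label{remove}
\rho(Z_j)\ge\int_{Z_j}\beta\Big(\frac{x-c_j}{R_j}\Big)\rho\ \ge\ h(R_j)+\eta .
\end{equation}

Next, let $x\in\RR^d$, $s\ge1$ and $S(x,s):=B(x,s)\cap\{W\le s^2\}$. Adding the element $(x,s/\eta)$ does not lower $W$ anywhere. On $S(x,s)$, it raises $W$ by at least $s^2\eta^{-2}-2s^2\ge s^2\eta^{-2}(1-2\eta)$. Therefore
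\[s^2\eta^{-2}\Big((1-2\eta)\rho(S(x,s))-h(s/\eta)-2\eta\Big)\le\eta,\]
which gives
\begin{equation}\label{add}
\rho(S(x,s))\le h(s)+\varepsilon .
\end{equation}
Taking $s=1$ proves (c). Since $\eta\log12\le\varepsilon$, we also get
\begin{equation}\label{add12}
\rho(S(c_j,12R_j))\le h(R_j)+2\varepsilon .
\end{equation}

(a) The first two assertions follow from \eqref{remove}. Suppose that $i\ne j$, $R_i\le R_j$ and $|c_i-c_j|<10R_j$. Then $S(c_j,12R_j)$ contains both $Z_i$ and $Z_j$. By \eqref{remove}, its mass is at least $h(R_j)+\eta_0$, which contradicts \eqref{add12}.

(b) By (a), we have $W=\beta_j$ on $B(c_j,4R_j)$, so this ball is contained in $S(c_j,12R_j)$. Subtracting \eqref{remove} from \eqref{add12} gives
\[\int_{B(c_j,4R_j)}\Big(1-\beta\Big(\frac{x-c_j}{R_j}\Big)\Big)\rho\le2\varepsilon .\]
The factor in front of $\rho$ is non-negative, and is at least $\frac1{16}$ on $\mathcal C_j$.

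(d) If $|x-c_j|\le2R_j$, then $B(x,4R_j)$ contains $Z_j$. Its mass exceeds $h(R_j)$, so $x\notin\Omega_4(\rho)$.

Assume in addition that $|x-c_j|\ge\frac12R_j$, and let $s\ge\theta$. If $s\le\frac14R_j$, then $B(x,s)\subset\mathcal C_j$, so that $\rho(B(x,s))\le\eta_0\le h(s/\theta)$. Otherwise, let $s':=4s\ge R_j$. If $i\ne j$ and the support of $\beta_i$ meets $B(x,s')$, then
\[10R_i\le|c_i-c_j|\le2R_i+s'+2R_j\le2R_i+3s',\]
and so $R_i\le s'$. Hence $W\le s'^2$ on $B(x,s')$, and \eqref{add} yields
\[\rho(B(x,s))\le h(4s)+\varepsilon=h(s/\theta).\qedhere\]
\end{proof}

\subsection{\underline{Step 2}: Virial inequality for an almost optimal weight}

Fix a function $\chi\in\mathscr C_c^\infty(B(0,3))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,2)$, and set $\chi_j:=\chi((x-c_j)/R_j)$.

\begin{Prop}\label{prop:virial}
For suitable $\eta_0=\eta_0(d)$ and $\eta=\eta(d,M)$, the following holds. Let $v\in H^1(\RR^d)$ have mass at most $M$, and let $\cB$ be almost optimal for $\rho=|v|^2$. Let $\psi$ be a smooth function, affine on each ball $B(c_j,2R_j)$, such that $|\nabla^2\psi|\le1$ and $|\Delta^2\psi|\le1$. Then
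\begin{equation}\label{virineq}
\mathcal V(W_\cB+\psi,v)+16E(v)\ge\int_{\Omega_4(\rho)}|\nabla v|^2-\frac{\theta^2}{32}\int_{\Omega_\theta(\rho)}|\nabla v|^2-C .
\end{equation}
\end{Prop}

\begin{proof}
Let $H:=2I+\nabla^2(W_\cB+\psi)$. Since $R_j\ge1$, we have $|\Delta^2(W_\cB+\psi)|\le C_d$. By \eqref{virial} and the identity $\frac{16}q=\frac{8d}{d+2}$, the left-hand side of \eqref{virineq} is at least
\begin{equation}\label{lhs}
4\,\mathrm{Re}\int H(\nabla v,\nabla\overline v)-\frac4{d+2}\int\tr H\,|v|^q-C_dM .
\end{equation}
Define $g:=\sigma(|x-c_j|/R_j)$ on each ball $B(c_j,2R_j)$, and $g:=1$ elsewhere. Then $|\nabla g|\le C_d$. Inside these balls we use \eqref{hess}, and outside them we have $I\le H\le3I$. Hence, on the whole space,
\begin{equation}\label{Hg}
H\ge g^nI,\qquad\tr H\le C_d\,g^{n-1}=C_d\,g^{2d}.
\end{equation}

Set $\xi_1:=g^d\sum_j\chi_j$ and $\xi_2:=1-\sum_j\chi_j$, so that $g^{2d}\le2\xi_1^2+2\xi_2^2$. The function $\xi_1$ is supported in the annuli $\mathcal C_j$, and a ball of radius $1$ meets at most one of them. Where $\xi_2>0$, we have $W_\cB=0$ and $g=1$. We apply the weighted Gagliardo--Nirenberg inequality of the Appendix (Lemma A) to $\xi_1$ and to $\xi_2$. By (b) and (c) of Lemma \ref{lem:config}, we obtain
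\[\frac4{d+2}\int\tr H\,|v|^q\le C_1\varepsilon^{\frac2d}\int g^{n-1}|\nabla v|^2+C_1\eta_0^{\frac2d}\int g^n|\nabla v|^2+C_dM,\]
where $C_1$ depends only on $d$.

We fix $\eta_0$ so that $C_1\eta_0^{2/d}\le1$. Then $b:=C_1\varepsilon^{2/d}\le1$. Distinguishing the cases $g\ge b$ and $g<b$, we see that
\[b\,g^{n-1}\le g^n+b^n\,\mathbf 1_{\{0<g<1\}}.\]
Together with \eqref{Hg}, this shows that \eqref{lhs} is at least
\[2\int g^n|\nabla v|^2-b^n\int_{\{0<g<1\}}|\nabla v|^2-C .\]
By Lemma \ref{lem:config} (d), we have $g=1$ on $\Omega_4(\rho)$ and $\{0<g<1\}\subset\Omega_\theta(\rho)$.

Finally, $b^n\le C_1^n\varepsilon^4$ because $2n/d\ge4$. As $\eta\to0$, we have $\varepsilon\sim\eta\log\frac1\eta$, whereas $\theta$ is a fixed multiple of $\eta$. We can therefore fix $\eta$ so that $b^n\le\theta^2/32$.
\end{proof}

\subsection{\underline{Step 3}: Conclusion of the proof of Theorem \ref{th:apriori}}

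Let $u$ be as in the theorem and let $\rho(t):=|u(t)|^2$. We write
\[\zeta(t):=(\tau-|t-t_0|)_+,\qquad D^2f:=f(t_0+\tau)-2f(t_0)+f(t_0-\tau).\]
Recall that $D^2f=\int\zeta f''$ whenever $f$ is continuous and $f''$ is a measure bounded from below. For $r>0$, set
\[X(r):=\int\zeta(t)\int_{\Omega_r(\rho(t))}|\nabla u(t)|^2\,dx\,dt,\qquad P(r):=r^2+\frac{\tau^2}{r^2}+|E|\tau^2 .\]
The domain of integration is closed in $(t,x)$. Moreover $X$ is a bounded function of $r$, since $u$ is bounded in $H^1$ on $[t_0-\tau,t_0+\tau]$. Only the finiteness of this bound will be used.

\begin{Lem}\label{lem:onescale}
There exists $\kappa=\kappa(d,M)>0$ with the following property. If $r>0$ and $\phi$ is a smooth bounded function with $|\nabla^k\phi|\le\kappa r^{2-k}$ for $k=2,3,4$, then
\begin{equation}\label{onescale}
X(4r)\le\frac{\theta^2}{32}X(\theta r)+D^2\!\int\phi\,\rho+CP(r).
\end{equation}
\end{Lem}

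\begin{proof}
Replacing $u$ by $r^{d/2}u(r^2t,rx)$, $\tau$ by $\tau/r^2$ and $\phi$ by $r^{-2}\phi(rx)$ divides every term of \eqref{onescale} by $r^2$. We may thus assume $r=1$.

Let $\mathcal A$ be the set of configurations which satisfy (a) of Lemma \ref{lem:config}. By that lemma, $J^*$ is also the supremum of $J$ over $\mathcal A$. For $\cB\in\mathcal A$, define
\[\phi_\cB(x):=\phi(x)-\sum_j\chi_j(x)\big(\phi(x)-\phi(c_j)-\nabla\phi(c_j)\cdot(x-c_j)\big).\]
This function is affine on each $B(c_j,2R_j)$. Since $1\le R_j\le\overline R$, Taylor's formula gives
\[|\phi_\cB-\phi|\le C_d\kappa\overline R^2,\qquad|\nabla^2\phi_\cB|+|\Delta^2\phi_\cB|\le C_d\kappa .\]
We fix $\kappa$ so that the first bound is at most $\frac\eta{2M}$ and the second is at most $1$. Consider
\[G_\cB(t):=J(\cB,\rho(t))+\int\phi_\cB\,\rho(t),\qquad G(t):=\sup_{\cB\in\mathcal A}G_\cB(t).\]

The supremum is attained. Indeed, $G_\cB(t)-\int\phi\rho(t)$ is a sum of at most $M/\eta_0$ terms, each one continuous in the corresponding $(c_j,R_j)$. Such a term is negative when $|c_j|$ is large, and the element can then be removed. So the supremum is taken over a compact set.

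Since $|\int(\phi_\cB-\phi)\rho(t)|\le\eta/2$, any maximizer $\cB(t)$ is almost optimal for $\rho(t)$. By \eqref{Jbound}, we also have
\begin{equation}\label{Gclose}
\Big|G(t)-\int\phi\,\rho(t)\Big|\le C .
\end{equation}

The functions $G_\cB$, $\cB\in\mathcal A$, are equicontinuous and $\mathscr C^2$. By \eqref{virial}, their second derivatives are uniformly bounded on $[t_0-\tau,t_0+\tau]$. Hence $G$ is continuous, and $G+\Lambda t^2$ is convex for some $\Lambda$ depending on $u$. It follows that $G$ has a second order expansion at almost every $t$, and that the measure $G''$ is bounded below by this pointwise second derivative. At such a time $t$, the function $G_{\cB(t)}$ touches $G$ from below. By Proposition \ref{prop:virial}, the pointwise second derivative is therefore at least
\[\mathcal V\big(W_{\cB(t)}+\phi_{\cB(t)},u(t)\big)\ge\int_{\Omega_4(\rho(t))}|\nabla u|^2-\frac{\theta^2}{32}\int_{\Omega_\theta(\rho(t))}|\nabla u|^2-16E-C .\]
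We integrate against $\zeta$, whose integral is $\tau^2$, and use \eqref{Gclose}. This gives \eqref{onescale}.
\end{proof}

Apply \eqref{onescale} with $\phi=0$ at the scales $r_k:=(\theta/4)^kr$. Since $\theta r_k=4r_{k+1}$ and $P(r_k)\le(16/\theta^2)^kP(r)$, we obtain for all $l\ge1$
\[X(4r)\le\Big(\frac{\theta^2}{32}\Big)^lX(4r_l)+C\sum_{k=0}^{l-1}2^{-k}P(r).\]
The first term tends to $0$ as $l\to+\infty$, because $X$ is bounded. Thus
\begin{equation}\label{Xbound}
\forall\,r>0,\qquad X(r)\le CP(r).
\end{equation}

Since $h(\overline R)>M$, we have $\mathcal N(t)\subset\Omega_r(\rho(t))$ for $r=\sqrt\tau/\overline R$. So \eqref{kin} follows from \eqref{Xbound}.

To prove \eqref{zyg}, we may assume $\|\nabla^2\phi\|_{L^\infty}=1$. Let $r=\sqrt\tau$, and let $\tilde\phi$ be the convolution of $\phi$ with an even mollifier at scale $r$. Then $|\tilde\phi-\phi|\le C_d\tau$ and $|\nabla^k\tilde\phi|\le C_dr^{2-k}$ for $k=2,3,4$. We apply \eqref{onescale} to $\pm C_d^{-1}\kappa\tilde\phi$. Using $X(4r)\ge0$ and \eqref{Xbound}, we get $|D^2\int\tilde\phi\rho|\le CP(\sqrt\tau)$. This proves \eqref{zyg}, and with it Theorem \ref{th:apriori}.

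\section{Resolution of general solutions}\label{sec:blow}

Until subsection \ref{sub:glob}, $u$ is as in Theorem \ref{th:blow}. We set $M:=\max\{1,\|u\|_{L^2}^2\}$ and $\tau_0:=\min\{T/2,1/|E|\}$. For $\tau\le\tau_0$, the factor $\tau+|E|\tau^2$ in Theorem \ref{th:apriori} is at most $2\tau$.

\subsection{Convergence of the mass density}

\begin{Lem}\label{lem:modulus}
Let $\phi\in\mathscr C^2(\RR^d,\RR)$ be bounded, and let $m(t):=\int\phi|u(t)|^2$. For $\frac T2\le t<T$ and $0<\tau\le\tau'\le\tau_0$, we have
\begin{equation}\label{modulus}
|m(t)-m(t-\tau)|\le C(d,M)\,\tau\Big(\frac{\|\phi\|_{L^\infty}}{\tau'}+\|\nabla^2\phi\|_{L^\infty}\log\frac{\tau'}\tau\Big).
\end{equation}
\end{Lem}

\begin{proof}
This is the classical modulus of continuity in the Zygmund class. Let $\omega(s):=(m(t)-m(t-s))/s$. By \eqref{zyg}, we have $|\omega(2s)-\omega(s)|\le C\|\nabla^2\phi\|_{L^\infty}$ whenever $2s\le\tau_0$. Choose $k\ge0$ such that $\tau'/2<2^k\tau\le\tau'$. Summing over $s=\tau,\dots,2^{k-1}\tau$ and using $|\omega(2^k\tau)|\le4M\|\phi\|_{L^\infty}/\tau'$ gives \eqref{modulus}.
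\end{proof}

In particular, $m(t)$ has a limit as $t\to T$ for all $\phi\in\mathscr C_c^\infty$. For $\phi=1-\chi(x/R)$, estimate \eqref{modulus} is uniform in $R\ge1$. Choosing first a time close to $T$ and then $R$ large, we see that the measures $|u(t)|^2dx$ are tight as $t\to T$. Hence there is a non-negative measure $\mu$, of total mass $\|u\|_{L^2}^2$, such that
\begin{equation}\label{narrow}
|u(t)|^2\rightharpoonup\mu\quad\text{as }t\to T,\quad\text{against bounded continuous functions.}
\end{equation}

\subsection{Control of the solution away from finitely many points}

Let $\eta_1\in(0,\eta_0]$ be a constant depending only on $d$, to be fixed in the next proof. The set
\[\cS:=\{x\in\RR^d\ |\ \mu(\{x\})\ge\eta_1\}=\{x_1,\dots,x_K\}\]
is finite. We put $m_k:=\mu(\{x_k\})$.

For a smooth function $\varphi:\RR^d\to[0,1]$ with bounded derivatives, $w=\varphi u$ solves
\begin{equation}\label{cut}
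\partial_tw=i\Delta w+i|u|^{\frac4d}w+e_\varphi,\qquad e_\varphi:=-i(2\nabla\varphi\cdot\nabla u+u\Delta\varphi).
\end{equation}
In this subsection, $C$ may depend on $u$ and on the sets involved.

\begin{Prop}\label{prop:away}
Let $F\subset\RR^d$ be a closed set disjoint from $\cS$. For all small $\tau>0$, we have
\begin{equation}\label{gradaway}
\int_{T-2\tau}^{T-\tau}\|\nabla u(t)\|_{L^2(F)}^2\,dt\le C,\qquad\int_{T-\tau}^T\|\nabla u(t)\|_{L^2(F)}\,dt\le C\sqrt\tau .
\end{equation}
Moreover, $u\in L^q([0,T)\times F)$.
\end{Prop}

\begin{proof}
For a set $U$, let $U_s:=\{x\ |\ \mathrm{dist}(x,U)\le s\}$. We can cover $F$ by finitely many sets $U$, each of them a ball or the complement of a ball, such that $\mu(U_{3\ell})<\eta_1$ for some $\ell\in(0,1]$. It is enough to treat one such $U$. By \eqref{narrow}, there exists $t_1<T$ such that
\[\forall\,t\in[t_1,T),\qquad\int_{U_{3\ell}}|u(t)|^2\le\eta_1 .\]

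Apply \eqref{kin} with $t_0=T-\frac32\tau$. For small $\tau$, the set $\mathcal N(t)$ contains $U_{2\ell}$. The weight in \eqref{kin} is at least $\frac\tau2$ on $[T-2\tau,T-\tau]$. This gives the first estimate in \eqref{gradaway}, on $U_{2\ell}$. The second one follows by the Cauchy--Schwarz inequality and a dyadic summation.

Now fix $t_2\in(t_1,T)$ and consider the finite quantity
\[f(s):=\int_{t_1}^{t_2}\int_{U_s}|u|^q,\qquad\ell\le s\le2\ell .\]
Given $s<s'$ in this range, take $\varphi$ equal to $1$ on $U_s$ and supported in $U_{s'}$, with $|\nabla^k\varphi|\le C_d(s'-s)^{-k}$ for $k=1,2$. By the gradient estimate on $U_{2\ell}$,
\[\|e_\varphi\|_{L^1([t_1,T),L^2)}\le C(s'-s)^{-2}.\]
On an interval $I\subset[t_1,t_2]$, the Strichartz estimates applied to \eqref{cut} give
\[\|\varphi u\|_{L^q(I\times\RR^d)}\le C_d\Big(\sqrt{\eta_1}+\|e_\varphi\|_{L^1(I,L^2)}+\|u\|_{L^q(I\times U_{s'})}^{\frac4d}\|\varphi u\|_{L^q(I\times\RR^d)}\Big).\]
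There exists $\alpha=\alpha(d)>0$ such that the last term can be absorbed as soon as $\int_I\int_{U_{s'}}|u|^q\le\alpha$. We split $[t_1,t_2]$ into at most $1+f(s')/\alpha$ intervals with this property. Summing the $q$-th powers of the resulting estimates, we find
\[f(s)\le C_d\,\eta_1^{\frac q2}\Big(1+\frac{f(s')}\alpha\Big)+C(s'-s)^{-2q}.\]
We fix $\eta_1$ so that $C_d\eta_1^{q/2}/\alpha\le2^{-2q-1}$. With $s_k:=(2-2^{-k})\ell$, we obtain
\[f(s_k)\le2^{-2q-1}f(s_{k+1})+C\,2^{2qk}.\]
Since $f\le f(2\ell)<+\infty$, iteration yields $f(\ell)\le2C$. This bound does not depend on $t_2$, which ends the proof.
\end{proof}

Let $\varphi$ vanish near $\cS$. By Proposition \ref{prop:away}, the last two terms in the equation \eqref{cut} for $w$ belong to $L^{q'}_{t,x}+L^1_tL^2_x$ on $[0,T)$. By the Strichartz estimates, $\varphi u(t)$ converges in $L^2$ as $t\to T$. This defines $u^*\in L^2(\RR^d)$, and we have
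\begin{equation}\label{mu}
u(t)\rightharpoonup u^*\ \text{ weakly in }L^2,\qquad\mu=\sum_{k=1}^Km_k\delta_{x_k}+|u^*|^2 .
\end{equation}
Assertion (i) and the mass identity are proved.

If $\cS$ were empty, $u$ would have finite size on $[0,T)$. Since $|\nabla N(u)|\le C_d|u|^{4/d}|\nabla u|$, the Strichartz estimates would then bound $\nabla u$ in $L^\infty([0,T),L^2)$, which is excluded. Hence $K\ge1$.

\subsection{Control of the concentrated masses}

Choose functions $\varphi_k\in\mathscr C_c^\infty(\RR^d,[0,1])$ with disjoint supports, such that $\varphi_k=1$ near $x_k$. Define
\[z_k(t):=e^{i(t-T)\Delta}(\varphi_ku^*),\qquad w_k:=\varphi_ku-z_k .\]
From (i) and \eqref{mu}, we have as $t\to T$
\begin{equation}\label{wk}
\|w_k(t)\|_{L^2}^2\to m_k,\qquad\Big\|u(t)-u^*-\sum_{k=1}^Kw_k(t)\Big\|_{L^2}\to0 .
\end{equation}

\begin{Lem}\label{lem:size}
Let $t_n\to T$ with $t_n<T$, and let $v_n$ be the maximal $L^2$ solution of \eqref{NLS} such that $v_n(t_n)=w_k(t_n)$. Consider the two parts of its lifespan which lie in $(-\infty,t_n]$ and in $[t_n,T)$. The sizes of $v_n$ on both parts tend to $+\infty$.
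\end{Lem}

\begin{proof}
We have $\partial_tw_k=i(\Delta w_k+N(w_k))+e$, where
\[e:=e_{\varphi_k}+i\big(\varphi_k-\varphi_k^{1+\frac4d}\big)N(u)+i\big(N(w_k+z_k)-N(w_k)\big).\]
The first two terms are supported away from $\cS$. By Proposition \ref{prop:away}, their norm in $L^1_tL^2_x+L^{q'}_{t,x}$ on $[t,T)$ tends to $0$ as $t\to T$. The third term is bounded by $C_d(|w_k|+|z_k|)^{4/d}|z_k|$, and the size of $z_k$ on $[t,T)$ tends to $0$. Thus, for fixed $L$, the norm of $e$ tends to $0$ as $t\to T$, uniformly over the subintervals of $[t,T)$ on which $w_k$ has size at most $2L$.

The size of $w_k$ on $[t,T)$ is infinite for every $t<T$. Otherwise $w_k(t)$ would converge strongly in $L^2$, and $\mu$ would have no atom at $x_k$. Hence, for large $n$, there exist $t_n^-<t_n<t_n^+<T$ such that $w_k$ has size $L$ on $[t_n^-,t_n]$ and on $[t_n,t_n^+]$. Moreover $t_n^-\to T$. By (Q1), $v_n$ exists on both intervals and has size $L+\mathrm o(1)$ on each. Since $L$ is arbitrary, the lemma follows.
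\end{proof}

By \eqref{wk}, the mass of $v_n$ tends to $m_k$. Lemma \ref{lem:size} and the first part of (Q2) then imply $m_k\ge\|Q\|_{L^2}^2$.

\subsection{End of the proof of Theorem \ref{th:blow}}

Let $R:=A\sqrt{T-t}$, with $t$ so close to $T$ that $R^2\le\tau_0$. Let $\phi$ be either $\chi((x-x_k)/R)$ or $\chi(3(x-x_k)/R)$. The first function is above the indicator of $B_k(t)$ and the second is below it. We apply \eqref{modulus} with $\tau'=R^2$ between the time $t$ and a time tending to $T$. This gives
\[\Big|\int\phi\,|u(t)|^2dx-\int\phi\,d\mu\Big|\le C(d,M)\frac{\log A}{A^2}.\]
As $t\to T$, we have $\int\phi\,d\mu\to m_k$. Since $K\le M/\|Q\|_{L^2}^2$, this bounds the sum in \eqref{parab}.

Let $O_t:=\RR^d\setminus\bigcup_kB_k(t)$. By the previous bound and the mass identity,
\[\limsup_{t\to T}\|u(t)\|_{L^2(O_t)}^2\le\|u^*\|_{L^2}^2+C(d,M)\frac{\log A}{A^2}.\]
On the other hand, $\mathbf 1_{O_t}u^*\to u^*$ strongly and $u(t)\rightharpoonup u^*$ weakly in $L^2$, so that $\int_{O_t}u(t)\overline{u^*}\to\|u^*\|_{L^2}^2$. Expanding $\|u(t)-u^*\|_{L^2(O_t)}^2$ completes the proof of (ii). Assertion (iii) is proved in the Appendix.

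\subsection{The case of minimal concentration}

Assume that $d\le15$ and $m_k=\|Q\|_{L^2}^2$. Take any sequence $t_n\to T$, and let $v_n$ be as in Lemma \ref{lem:size}. By (Q2), after extraction,
\[\Big\|w_k(t_n)-\lambda_n^{-\frac d2}\Psi\Big(\frac{x-y_n}{\lambda_n}\Big)e^{i(\xi_n\cdot x+\gamma_n)}\Big\|_{L^2}\to0\]
for some parameters and some $\Psi$ with $\|\Psi\|_{L^2}=\|Q\|_{L^2}$. By (Q1) and Lemma \ref{lem:size}, the solution with initial datum $\Psi$ has infinite size in both time directions. By (Q3) it is a soliton, so we may take $\Psi=Q$ after changing the parameters.

A soliton has finite size on bounded time intervals. By (Q1) again, for each fixed $S$, the size of $v_n$ on $[t_n,t_n+S\lambda_n^2]$ stays bounded. Lemma \ref{lem:size} then forces $(T-t_n)/\lambda_n^2\to+\infty$. Next, $w_k=\varphi_k(u-u^*)+\mathrm o(1)$ in $L^2$. So \eqref{parab}, with $A$ large and fixed, shows that $B_k(t_n)$ carries at least half of the mass of $w_k(t_n)$ for large $n$. Hence $|y_n-x_k|\le(A+1)\sqrt{T-t_n}$ for large $n$.

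The sequence $(t_n)$ was arbitrary. In view of \eqref{wk}, the first part of Theorem \ref{th:min} follows.

\subsection{Global solutions}\label{sub:glob}

Let $u$ be as in Theorem \ref{th:glob}. Finite variance is propagated by the flow \cite[Section 6.5]{caz}. Hence \eqref{pc} defines a solution $v\in\mathscr C([-1,0),H^1(\RR^d))$.

If $v$ does not blow up at time $0$, we set $K:=0$ and $v^*:=v(0)$. Otherwise, Theorem \ref{th:blow} provides a profile $v^*$, masses $m_k$ and points which we denote by $v_k$. The transformation \eqref{pc} is unitary on $L^2$ at each time, and $x\mapsto x/t$ maps $B(v_kt,A\sqrt t)$ onto $B(v_k,A\sqrt{1/t})$. By the standard asymptotics of the free flow, there exists $u_+\in L^2$ such that
\[\Big\|t^{-\frac d2}e^{i\frac{|x|^2}{4t}}v^*\Big(\frac xt\Big)-e^{it\Delta}u_+\Big\|_{L^2}\to0\qquad\text{as }t\to+\infty .\]
Theorem \ref{th:glob} now follows from \eqref{parab} applied to $v$.

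Finally, consider a bubble of $v$ at time $-1/t$, with scale $\lambda=\mathrm o(t^{-1/2})$ and center $y$. By \eqref{pc}, it becomes a bubble with scale $t\lambda=\mathrm o(\sqrt t)$ and center $ty$, multiplied by $e^{i|x|^2/4t}$. This factor is a plane wave times $e^{i|x-ty|^2/4t}$. By dominated convergence, the last exponential can be replaced by $1$ up to an error $\mathrm o(1)$ in $L^2$. This proves the second part of Theorem \ref{th:min}.

\section*{Appendix}

\subsection*{A weighted Gagliardo--Nirenberg inequality}

\begin{LemA}
Let $\xi\ge0$ be bounded and Lipschitz, and let $v\in H^1(\RR^d)$. Assume that $\int_{B(x,1)\cap\{\xi>0\}}|v|^2\le m$ for all $x\in\RR^d$. Then
\[\int\xi^2|v|^q\le C_d\,m^{\frac2d}\int\Big(\xi^2|\nabla v|^2+\big(\xi^2+|\nabla\xi|^2\big)|v|^2\Big).\]
\end{LemA}

\begin{proof}
Assume first that $\xi$ is supported in a ball of radius $1$, and let $Y:=\|\xi\nabla v\|_{L^2}^2+\|v\nabla\xi\|_{L^2}^2$.

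For $d\ge3$, the H\"older and Sobolev inequalities give
\[\int\xi^2|v|^q\le m^{\frac2d}\|\xi v\|_{L^{2d/(d-2)}}^2\le C_d\,m^{\frac2d}Y.\]
For $d\le2$, the Cauchy--Schwarz inequality gives $\|\nabla(\xi|v|^2)\|_{L^1}^2\le8mY$. If $d=2$, we conclude by the embedding $\dot W^{1,1}(\RR^2)\subset L^2(\RR^2)$. If $d=1$, we use
\[\int\xi^2|v|^6\le m\,\big\|\xi|v|^2\big\|_{L^\infty}^2\le8m^2Y.\]

In general, take smooth functions $\pi_k\ge0$, supported in balls of radius $1$, with $\sum_k\pi_k^2=1$ and $\sum_k|\nabla\pi_k|^2\le C_d$. Apply the first case to each $\xi\pi_k$ and sum.
\end{proof}

\subsection*{Proof of Theorem \ref{th:blow} (iii)}

Let $\varphi$ be a cut-off as in \eqref{cut} which vanishes near $\cS$, and let $w:=\varphi u$. Let $F$ be a closed set, disjoint from $\cS$, which contains all the points within some fixed distance of the support of $\varphi$. Put $\tilde u:=u\mathbf 1_F$, and write $f^y:=f(\cdot+y)$. For small $|y|$, we have pointwise
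\[|\varphi^yN(u^y)-\varphi N(u)|\le C\big(|\tilde u|+|\tilde u^y|\big)^{\frac4d}\big(|w^y-w|+|y||\tilde u|\big).\]
By Proposition \ref{prop:away}, the size of $\tilde u$ on $[t,T)$ is small when $t$ is close to $T$. The Strichartz estimates applied to $w^y-w$ then give
\[\|(\varphi u^*)^y-\varphi u^*\|_{L^2}\le C\Big(|y|\,\|\nabla w(t)\|_{L^2}+|y|+\int_t^T\|e_\varphi\|_{L^2}\,ds\Big).\]
By \eqref{gradaway}, we can choose $t\in[T-2|y|,T-|y|]$ such that $\|\nabla w(t)\|_{L^2}\le C|y|^{-1/2}$. The right-hand side is then at most $C|y|^{1/2}$. Hence $\varphi u^*\in H^s(\RR^d)$ for all $s<\frac12$.

\small
\begin{thebibliography}{99}

\bibitem{BW} J. Bourgain and W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 25 (1997), 197--215.

\bibitem{CSZ} D. Cao, Y. Su and D. Zhang, On uniqueness of multi-bubble blow-up solutions and multi-solitons to $L^2$-critical nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 247 (2023); arXiv:2105.14554.

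\bibitem{caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.

\bibitem{CF} R. C\^ote and X. Friederich, On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 46 (2021); arXiv:2006.10987.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, \emph{Rev. Mat. Iberoam.} 27 (2011), 273--302.

\bibitem{dod0} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, \emph{Adv. Math.} 285 (2015), 1589--1618.

\bibitem{dod1} B. Dodson, A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton, \emph{Ann. PDE} 9 (2023); arXiv:2106.02723.

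\bibitem{dod2} B. Dodson, A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton, \emph{Anal. PDE} 17 (2024).

\bibitem{graf} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, \emph{Comm. Math. Phys.} 132 (1990), 73--101.

\bibitem{HJW} A. Hassell, Q. Jia and X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation, arXiv:2610.29265.

\bibitem{jia} Q. Jia, Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data, arXiv:2608.20072.

\bibitem{KV} R. Killip and M. Visan, Nonlinear Schr\"odinger equations at critical regularity, in \emph{Evolution equations}, Clay Math. Proc. 17, Amer. Math. Soc., 2013, 325--437.

\bibitem{KK} B. Kwak and S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.

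\bibitem{LY} B. Liu and B. Yang, Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$, arXiv:2612.14554.

\bibitem{MM} Y. Martel and F. Merle, Multi solitary waves for nonlinear Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006), 849--864.

\bibitem{MaR} Y. Martel and P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018), 701--737.

\bibitem{merle} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990), 223--240.

\bibitem{merle93} F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power, \emph{Duke Math. J.} 69 (1993), 427--454.

\bibitem{MR} F. Merle and P. Rapha\"el, Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 253 (2005), 675--704.

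\bibitem{MT} F. Merle and Y. Tsutsumi, $L^2$ concentration of blow-up solutions for the nonlinear Schr\"odinger equation with critical power nonlinearity, \emph{J. Differential Equations} 84 (1990), 205--214.

\bibitem{nawa} H. Nawa, Asymptotic and limiting profiles of blowup solutions of the nonlinear Schr\"odinger equation with critical power, \emph{Comm. Pure Appl. Math.} 52 (1999), 193--270.

\bibitem{OT} T. Ogawa and Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation, \emph{J. Differential Equations} 92 (1991), 317--330.

\bibitem{tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007), 1--53.

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, Minimal-mass blowup solutions of the mass-critical NLS, \emph{Forum Math.} 20 (2008), 881--919.

\end{thebibliography}

\end{document}
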